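\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand\bG{{\mathbf G}}
\newcommand\bJ{{\mathbf J}}
\newcommand\bL{{\mathbf L}}
\newcommand\bS{{\mathbf S}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\BF{{\mathbb F}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cY{{\mathcal Y}}
\newcommand\fg{{\mathfrak g}}
\newcommand\GF{{\bG^F}}
\newcommand\Gsc{\bG_{\mathrm{sc}}}
\newcommand\inv{^{-1}}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\Rad{Rad}
\DeclareMathOperator\Sym{Sym}
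\title[Sylow subgroups of matrix groups]{Finding the Sylow subgroups of a matrix group in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a Monte Carlo algorithm which, from generators of any group $G$ of
matrices over a finite field and any prime $\ell$, computes generators of a
Sylow $\ell$-subgroup of $G$ in time polynomial in the length of the input. It
uses no oracle for discrete logarithms or for integer factorization, and assumes
nothing about the characteristic $p$ or the composition factors. We obtain in
the same way the solvable radical of $G$ and $O_p(G)$.
\end{abstract}
\maketitle

\section{Introduction}
\begin{definition}\label{setting}
A {\em matrix group} is a subgroup $G$ of $\GL_m(\BF_p)$ given by a list of
generators; groups over larger finite fields are included by restriction of
scalars. We fix a prime $\ell$ and let $N$ be the number of bits of the input
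$(G,\ell)$. A number is {\em small} if it is bounded by a fixed polynomial in
$N$. We {\em can find} an object if a randomized algorithm, with no oracle,
returns it with probability at least $1-\epsilon$ in time polynomial in $N$ and
$\log(1/\epsilon)$. To find a subgroup is to find generators for it.
\end{definition}
We prove that we can find a Sylow $\ell$-subgroup of every matrix group (Theorem
\ref{main}). For permutation groups the corresponding problem was solved in 1985
by \cite{K}. For matrix groups \cite{Lu} solved it when $G$ is solvable and the
primes other than $p$ dividing $|G|$ are small. The algorithms of \cite{KS2}
apply to non-solvable groups, but their cost is polynomial in the size of the
fields involved rather than in its logarithm. Sylow subgroups were constructed
in \cite{Sta} for classical groups in their natural representation, and in
\cite{Baa} for Suzuki and Ree groups.

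Over large fields, order and membership are hard problems of number theory
already for $m=1$, so it is customary to allow oracles for factorization and
discrete logarithms. With them, \cite{BBS} computes $|G|$ and decides membership
for odd $p$, and \cite{HLO} computes a composition series when there is no
composition factor of type ${}^2B_2$, ${}^2G_2$, ${}^2F_4$ or ${}^3D_4(2^f)$.
Without oracles, \cite{BB} and \cite{BBS} describe the quotient of $G$ by its
solvable radical $\Rad(G)$. The question of finding $O_p(G)$ goes back to
\cite{BB}; the method of involution centralizers \cite{PW} needs $p$ odd. As far
as we know, no polynomial algorithm for the Sylow subgroups of a general matrix
group has been given, even with both oracles.

Discrete logarithms usually enter when elements are written as words in the given
generators. We do not compute such words in the groups of Lie type over large
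fields. Instead we obtain the required matrices by linear algebra on the
composition factors of $\BF_p^m$, and lift them through $O_p$ by solving for
$1$-cocycles. The elements we lift normalize a Sylow torus, and this reduces the
problem to solvable groups. The results we quote depend on the classification of
finite simple groups.

\section{The lifting theorems}
We may assume that $N$ exceeds any given absolute constant. By a {\em word} we
mean a straight-line program of small length. The integer $|\GL_m(\BF_p)|<2^N$
is known, so we can compute the $\ell$-part of an element, and its part for $p$
or for any small prime, without factoring.

For a matrix group $H$ we choose a basis of $V=\BF_p^m$ adapted to a composition
series of the $H$-module $V$, and write $\bar h$ for the block diagonal part of a
block triangular matrix $h$. Thus $\bar H$ is completely reducible and the kernel
of $H\to\bar H$ is $O_p(H)$.

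\subsection*{Known algorithms}
\begin{proposition}\label{known}
Let $H$ be a matrix group.
\begin{enumerate}
\item {\em(\cite{Ba}, \cite[Chapter 2]{Se})} We can find random elements of $H$,
as words in the generators, each element having probability between $0.9/|H|$
and $1.1/|H|$. We can find normal closures and the derived series. This holds
for any black-box group.
\item {\em(\cite{Ro})} Over an extension of $\BF_p$ of small degree we can factor
polynomials, and find a composition series of a module given by matrices.
\item {\em(\cite{Lu})} We can decide whether $H$ is solvable. If it is, and all
primes other than $p$ dividing $|H|$ are small, we can find $|H|$, a word for any
element, a presentation, a composition series, kernels of homomorphisms and
Sylow subgroups.
\item {\em(\cite{Se}, \cite{K})} In a permutation group of small degree we can
find the order, a word for any element, a presentation, a Sylow $\ell$-subgroup
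containing a given $\ell$-subgroup, and an element conjugating one Sylow
$\ell$-subgroup to another.
\item {\em(\cite{BB}, \cite{BBS})} We can find subgroups of $H$ whose images in
$H/\Rad(H)$ are the simple factors of its socle, and the names of these factors.
\item {\em(\cite{BLNPS}, \cite{KS1})} If $H/\Rad(H)$ is a known alternating group,
or a known simple classical group over a field of small size, we can find an
isomorphism with the usual copy of that group and evaluate it in both directions.
\end{enumerate}
\end{proposition}
In (6) we regard $H/\Rad(H)$ as a black-box group; membership in $\Rad(H)$ is
decided by testing a normal closure for solvability.

\subsection*{Coprime lifting}
The next two lemmas are the usual averaging argument of Schur and Zassenhaus,
arranged so that only products in $Y$ are computed. In both, $Y$ is a matrix
group and $B$ is a solvable normal $\ell'$-subgroup, which need not be given.

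\begin{lemma}\label{cyclic}
Given $\ell$-elements $a,b\in Y$ with $aB=bB$, we can find
$c\in B\cap\langle a,b\rangle$ such that $a^c=b$.
\end{lemma}
\begin{proof}
Let $r$ be the $\ell$-part of $|\GL_m(\BF_p)|$ and $r'$ its inverse modulo the
$\ell'$-part. Assume first $B$ abelian. Put $z_i=a^{-i}b^i\in B$ and
$s_j=\prod_{0\le i<j}z_i$. From $z_{i+j}=z_i^{a^j}z_j$ we get
$s_{i+j}=s_j\,s_i^{a^j}z_j^i$, so $s_r$ is computed by doubling. As $z_r=z_0=1$
we have $s_r=s_r^az_1^r$. Hence $c=s_r^{r'}$ satisfies $c=c^az_1=a\inv cb$, that
is $a^c=b$.

In general the same formulae give $c\in B\cap\langle a,b\rangle$ with
$a^c\equiv b$ modulo $[B,B]$. We replace $a$ by $a^c$ and repeat, at most $N$
times.
\end{proof}

\begin{lemma}\label{coprime}
Let $y_1,\ldots,y_k\in Y$ map to $\ell$-elements of $Y/B$. Assume that for $j<i$
we know words $w_{ij}$ such that $y_j^{y_i}\equiv w_{ij}(y_1,\ldots,y_{i-1})$
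modulo $B$. Then we can find $x_i\in y_iB$ generating an $\ell$-group.
\end{lemma}
\begin{proof}
Assume that for $j<i$ we have found an $\ell$-element $x_j\in y_jB$ normalizing
$P_{j-1}:=\langle x_1,\ldots,x_{j-1}\rangle$. The $\ell$-group $P_{i-1}$ embeds
in $Y/B$, so $y_i$ induces an automorphism $\alpha$ of it, and we know
$\alpha(x_j)=w_{ij}(x_1,\ldots,x_{i-1})$.

Let $j<i$ and let $y\in y_iB$ satisfy $x_s^y=\alpha(x_s)$ for $s<j$. Lemma
\ref{cyclic} applied to $a=x_j^y$ and $b=\alpha(x_j)$ gives an element $c$. Both
$a$ and $b$ normalize $\alpha(P_{j-1})$, so $c$ does; as $c\in B$, it centralizes
this $\ell$-group. Thus $x_s^{yc}=\alpha(x_s)$ for $s\le j$. Starting from
$y=y_i$ we reach an element of $y_iB$ normalizing $P_{i-1}$, and we let $x_i$ be
its $\ell$-part.
\end{proof}

\begin{proposition}\label{solvable}
We can find a Sylow $\ell$-subgroup of any solvable matrix group $Y$.
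\end{proposition}
\begin{proof}
Let $\pi$ be the set of primes greater than $m+1$ and different from $p$. By the
Fong--Swan theorem $\bar Y$ has a faithful complex representation of degree $m$.
So by It\^o's theorem \cite[Chapter 14]{Is} its Sylow subgroups for the primes in
$\pi$ are normal and abelian. Let $A$ be their product and $\cC$ the commutant of
$A$ in $\End(V)$.

We first find $\cC$. Let $\chi\ne\chi'$ be characters of $A$ occurring in
$V\otimes\overline\BF_p$. Their common stabilizer $Y_0$ in $\bar Y$ has index at
most $m^2$. If $\chi$ has multiplicity $e$ and $y\in Y_0$ has $\pi$-part $y_\pi$,
then $\chi(y_\pi)^e$ is the $\pi$-part of the determinant of $y$ on the
$\chi$-eigenspace. As $e\le m$, it follows that $y\mapsto\chi(y_\pi)$ is a
homomorphism on $Y_0$ extending $\chi$, and likewise for $\chi'$. So
$\chi(y_\pi)\ne\chi'(y_\pi)$ for a proportion at least $1/(2m^2)$ of the elements
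of $\bar Y$. The $\pi$-parts of a small number of random elements thus have the
same common eigenspaces as $A$, and their commutant is $\cC$.

The kernel $Z$ of the action of $\bar Y$ on $\cC$ by conjugation is
$\bar Y\cap\BF_p[A]$, by the double centralizer theorem. It is an abelian
$p'$-group containing $A$. Hence \ref{known}(3) applies to
$\bar Y/Z\le\GL(\cC)$. Evaluating a presentation of this group in $Y$ and taking
a normal closure, we find the preimage $Y_1$ of $Z$ in $Y$. We also find a list
$\Lambda$ of elements of $Y$ whose images generate a Sylow $\ell$-subgroup of
$\bar Y/Z$ along a composition series.

Let $\ell\ne p$. Take for $B$ the preimage in $Y$ of the $\ell'$-part of $Z$, and
for $y_1,\ldots,y_k$ the generators of $Y_1$ followed by $\Lambda$. Their images
generate a Sylow $\ell$-subgroup of $Y/B$, so by Lemma \ref{coprime} it is enough
to find the $w_{ij}$. The generators of $Y_1$ commute modulo $B$, which suffices
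if $\Lambda$ is empty. Otherwise $\ell$ is small, and we apply \ref{known}(3)
first in $\bar Y/Z$, then in the $\ell$-part of $Z$.

Let $\ell=p$. Lemma \ref{coprime}, applied in $\bar Y$ to $\Lambda$ with $B=Z$,
gives a Sylow $p$-subgroup of $\bar Y$; computing the same products in $Y$ gives
preimages of its generators. We adjoin $O_p(Y)$, which is the normal closure of
the commutators and the $p$-parts of the generators of $Y_1$.
\end{proof}

\subsection*{Lifting through the $p$-core}
In the next proposition the elements of $\cY$ are known only as matrices, not as
words in the images of the generators of $H$. Computing complements from linear
equations on cocycles is classical, see \cite{CNW}. We use a random test in place
of a presentation, as is done for another purpose in \cite{LNT}.

\begin{proposition}\label{lift}
Let $H$ be a matrix group and $L=\bar H$. Assume that we know a generating set
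$\cY$ of $L$ and can write any element of $L$ as a word in $\cY$. Then we can
find a preimage in $H$ of any element of $L$.
\end{proposition}
\begin{proof}
Let $U$ be the group of all block unitriangular matrices. We maintain a group
$\Gamma$ with $H\le\Gamma\le UL$, given by a set $X$ which consists of generators
of $Q:=\Gamma\cap U$ and of a preimage $\tilde y\in\Gamma$ of each $y\in\cY$. At
the start $\Gamma=UL$. By our assumption and by \ref{known}(3) for the $p$-group
$Q$, we can write any $\gamma\in\Gamma$ as a word $w_\gamma$ in $X$. We show how
to decrease $\Gamma$ or conclude that $\Gamma=H$. After at most $N$ steps the
$\tilde y$ lie in $H$, which proves the proposition.

We claim that $\Gamma\ne H$ if and only if, for some composition factor $M$ of
the $\BF_pL$-module $\End(V)$, a non-zero cocycle $\delta\in Z^1(\Gamma,M)$
vanishes on the generators of $H$. The zeros of a cocycle form a subgroup, whence
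one direction. Conversely, the filtration of $U$ by block superdiagonals shows
that the $\Gamma$-chief factors of $Q$ are such modules $M$. As $HQ=\Gamma\ne H$,
there is a chief factor $M=Q_1/Q_2$ with $HQ_1=\Gamma\ne HQ_2$. The group
$HQ_2/Q_2$ meets $M$ in a proper submodule, so it is a complement to $M$ in
$\Gamma/Q_2$. The projection on $M$ along this complement is the required cocycle.

Let us look for $\delta$ with values in a given $M$. For $a\in M^X$ and a word
$w$ in $X$, let $\delta_a(w)$ be the component in $M$ of the value of $w$ on the
elements $(a_x,x)$ of $M\rtimes\Gamma$; it is linear in $a$. Let $\cE\subset M^X$
be defined by the equations $\delta_a(w_h)=0$, where $h$ runs over the generators
of $H$. Then $\cE$ contains the restriction to $X$ of every cocycle vanishing on
$H$, so there is no $\delta$ if $\cE=0$.

Otherwise pick $a\ne0$ in $\cE$. The group $\Gamma_a$ generated by the $(a_x,x)$
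meets $M$ in $0$ or $M$. Take a word $w$ giving a random element of $\Gamma_a$,
let $\gamma$ be its value in $\Gamma$, and test whether
\begin{equation}\label{test}
\delta_a(w)=\delta_a(w_\gamma).
\end{equation}
If $\Gamma_a\cap M=0$, then $a$ extends to a cocycle $\delta$ as required, and
(\ref{test}) always holds. If $\Gamma_a\supset M$, it holds with probability at
most $1.1/|M|\le0.55$. In that case, repeating the test yields a linear equation
(\ref{test}) which all cocycles satisfy and $a$ does not. We add it to the
equations of $\cE$ and start again, at most $\dim M^X$ times.

Assume we have found $\delta$. Its restriction to $Q$ is a $\Gamma$-equivariant
homomorphism to $M$. It is non-zero since $\Gamma=QH$, thus onto. We replace $Q$
by its kernel, and each $\tilde y$ by $u\tilde y$, where $u\in Q$ satisfies
$\delta(u)=-\delta(\tilde y)$. This replaces $\Gamma$ by the group of zeros of
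$\delta$.
\end{proof}

\section{The simple sections}
In this section $S$ is a non-abelian simple group of order less than $2^N$, given
by its name.

\subsection*{Standard copies}
If $S$ is of Lie type we write $S=O^{p'}(\GF)$, where $\bG$ is simple adjoint of
rank $n$ and $F$ is a standard Steinberg endomorphism. Until Proposition
\ref{recognition}, $p$ denotes the characteristic of $S$. For $p=2$ we use type
$C_n$ instead of $B_n$, and we count the Tits group as sporadic. Let $\bT$ be the
standard torus, $\bU^\pm$ the standard maximal unipotent subgroups and $W$ the
Weyl group. On the characters of $\bT$ we have $F=q\phi$, with $\phi$ an isometry
of finite order and $q>1$ real; $q$ is irrational for Suzuki and Ree groups.

\begin{definition}\label{large}
We call $S$ {\em large} if it is of Lie type and $q>N^8$.
\end{definition}

If $|S|$ is small we list the elements of $S$ and, using a generating pair, those
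of $\Aut(S)$. If $S$ is alternating of degree $r\ge7$ we work in
$\Aut(S)=\Sym(r)$. In both cases we fix any generating pair as {\em standard
generators}, and \ref{words}, \ref{automorphisms} and \ref{overgroup} below follow
at once from \ref{known}(4). In their proofs we may thus assume that $S$ is of
Lie type, and that $n\ge9$ or $S$ is large. The standard generators are then the
usual generators of $(\bU^+)^F$ and $(\bU^-)^F$, which are explicit products of
root elements.

For $n\ge9$ the group $\bG$ is classical, and we represent its elements by
matrices up to scalars on the natural module $E$. For $n\le8$ we use the adjoint
representation, and ``bounded'' means bounded by an absolute constant. A {\em
bounded system} is a system of polynomial equations of bounded degree in a
bounded number of unknowns. By elimination and \ref{known}(2) we can decide if it
has a solution over $\overline\BF_p$, and find one in an extension of bounded
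degree of the field of coefficients.

The letter $K$ denotes an extension of $\BF_p$ of small degree, enlarged when
necessary, such that $\GF\le\bG(K)$. Consider the $p$-power Frobenius, the
standard graph automorphisms which commute with $F$, and the exceptional isogeny
when $\bG$ has one. They generate a solvable group $\cA$ of automorphisms of
$\bG(K)$, of small order, with $F$ in its center. The map
$\GF\rtimes\cA\to\Aut(S)$ is onto, see \cite[Theorem 2.5.1]{GLS}.

\begin{lemma}\label{words}
We can write any element of $S$ as a word in the standard generators. In Lie type
we can decide whether an element of $\GF$ lies in $S$.
\end{lemma}
\begin{proof}
Row reduction \cite{CMT} gives the Bruhat normal form $ut\dot wu'$ of an element
of $\GF$. By uniqueness $u,w,u'$ are fixed by $F$, and \ref{known}(3) gives words
for the elements of $(\bU^\pm)^F$. Each simple reflection $s$ of $W^F$ has a
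representative $\dot s$ which is a product of three such elements. We take
$\dot w$ to be a product of these, so it remains to treat $t\in\bT^F$.

We have $t\in S$ if and only if one of its preimages in the simply connected
cover $\Gsc$ is fixed by $F$. These preimages are found by extracting roots of
degree at most $n+1$. A fixed preimage is the product of its components in the
tori of the groups of rank one attached to the orbits of $F$ on simple roots. In
$\mathrm{SL}_2$ and $\mathrm{SU}_3$ the formulae of \cite[\S3 and \S11]{St} write
these components as products of a bounded number of elements of $(\bU^\pm)^F$. In
${}^2B_2$ and ${}^2G_2$ the torus is cyclic of order $q^2-1$, odd or twice odd.
Its involution, if any, lies in ${}^2G_2(3)$ and has a fixed expression. Its
elements of odd order have the form $t'^2=(t'\dot st'^{-1})\dot s\inv$, and $t'$
normalizes $(\bU^\pm)^F$.
\end{proof}

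\begin{lemma}\label{automorphisms}
The group $\Out(S)$ has small order. From the images of the standard generators
under an automorphism $\alpha$ of $S$ we can find a normal form for $\alpha$. With
normal forms we can evaluate, compose and invert automorphisms, and find the
element of $S$ which induces $\alpha$ if there is one.
\end{lemma}
\begin{proof}
The normal form is $x\sigma$, with $x\in\GF$ and $\sigma$ in the image of $\cA$.
For each $\sigma$ we solve $x\sigma(s)=\alpha(s)x$, where $s$ runs over the
standard generators. For $n\le8$ this is a bounded system. For $n\ge9$ we represent
$\sigma(s)$ and $\alpha(s)$ by unipotent matrices; the system is then linear, with
at most one non-zero solution up to scalars, and we test if it lies in $\GF$. The
last assertion follows from Lemma \ref{words}.
\end{proof}

\subsection*{Sylow tori}
We use the Sylow tori of \cite{BM} through the following statement, which is
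\cite[Theorem 3.2(2) and Proposition 2.19(3)]{EM} and includes the Suzuki and Ree
groups. Let $\ell\ne p$ divide $|\GF|$. Let $\eta\ge1$ be minimal such that
$q^\eta$ is an integer, and $d$ be the order of $q^\eta$ modulo $\ell$ (modulo $4$
if $\ell=2$). Exactly one $q$-cyclotomic factor $\Phi$ of the order polynomial of
$(\bG,F)$ divides $\Phi_d(x^\eta)$ and satisfies $\ell\mid\Phi(q)$. The Sylow
$\Phi$-tori are conjugate under $\GF$. If $\bS$ is one of them and
$\bL=C_\bG(\bS)$, then $N_\GF(\bS)$ contains a Sylow $\ell$-subgroup of $\GF$,
which is an extension of the $\ell$-part of $Z^0(\bL)^F$ by a Sylow
$\ell$-subgroup of $N_\GF(\bS)/\bL^F$.

\begin{proposition}\label{overgroup}
We can find a solvable subgroup of $\Aut(S)$ of index prime to $\ell$.
\end{proposition}
\begin{proof}
If $\ell=p$ we take the image of $(\bU^+)^F\rtimes\cA$, and if $\ell$ does not
divide $|\GF|$ that of $\cA$. Otherwise let $\bT'$ be an $F$-stable maximal torus
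of an $F$-stable Borel subgroup of $\bL$. The tori so obtained form a single
$\GF$-class, stable under the generators of $\cA$. The common normalizer of $\bS$
and $\bT'$ in $\GF$ contains $Z^0(\bL)^F$, and maps onto $N_\GF(\bS)/\bL^F$ by the
Frattini argument. Hence $N_\GF(\bT')$ has index prime to $\ell$.

The type $w\in W$ of $\bT'$ is characterized as follows: for a root $\zeta$ of
$\Phi$, the element $w\phi$ has a $\zeta$-eigenspace of maximal dimension and
preserves a positive system of the roots orthogonal to it. For $n\le8$ we find $w$
by running through $W$. For $n\ge9$, the signed permutation $w\phi$ is a product of
as many disjoint cycles as possible of minimal length with eigenvalue $\zeta$,
and has order at most $2$ on the remaining coordinates. In particular its order is
$O(n)$.

We next find $g\in\bG(K)$ such that $\nu:=g\inv F(g)$ normalizes $\bT$ and
represents $w$, up to replacing $w$ by an $F$-conjugate. This is an instance of
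Lang's theorem; see \cite{CM} for a general algorithm when $\bG$ is split and
$p>3$.

If $n\le8$ then $S$ is large. By Lemma \ref{generic} a random $s\in S$ is a
regular element of a torus of type $w$ with probability bounded below. We then
solve the bounded system $g\inv sg\in\bT$.

If $n\ge9$, let $\nu$ be a monomial matrix with entries $0,\pm1$ representing $w$
and preserving the form on $E$, if any. Outside the unitary case $F$ is induced by
a semilinear map $F_E$ of $E$. A power of $\nu F_E$ of exponent $O(n)$ is a
Frobenius map on coordinates, so linear algebra gives the $\BF_q$-space of vectors
fixed by $\nu F_E$. By Lang's theorem it is isometric to the space fixed by $F_E$.
Standard bases of the two spaces give an isometry $g$, which we multiply by a
rational reflection in the orthogonal case if needed, and $g\nu F_E=F_Eg$. In the
unitary case the same method gives $g_1$ with $g_1\inv F^2(g_1)=\nu F(\nu)$. Then
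$a=g_1\nu F(g_1)\inv$ satisfies $aF(a)=1$, and the equation $g_2\inv F(g_2)=a$ asks
for an isometry between two hermitian forms over $\BF_{q^2}$. We solve it with
standard bases and put $g=g_2g_1$.

Let $\hat C$ be the centralizer of $\nu F$ in $N_\bG(\bT)(K)\rtimes\cA$, and $C$ that
of $wF$ in $W\rtimes\cA$. Since $g(\nu F)g\inv=F$, the group $g\hat Cg\inv$ lies in
$\GF\rtimes\cA$, and it meets $\GF$ in $N_\GF(g\bT g\inv)$. The kernel of
$\hat C\to C$ is the group of fixed points of $\theta:t\mapsto\nu F(t)\nu\inv$ on
$\bT(K)$; we find it by Lemma \ref{torus}. Let $v\sigma\in C$ and let
$\dot v\in\bG(\BF_p)$ represent $v$. For $t\in\bT(K)$ we have
$t\dot v\sigma\in\hat C$ if and only if
$$t\inv\theta(t)=\dot v\,\sigma(\nu)F(\dot v)\inv\nu\inv.$$
The right side lies in $\bT$, so by Lang's theorem there is a solution in $\bT$. It
lies in $\bT(K)$, because $gt\dot v\sigma(g)\inv\in\GF\le\bG(K)$. Lemma \ref{torus}
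finds one.

Thus $\hat C\to C$ is onto and we can find preimages. Also $C\to\cA$ is onto, since
the class of $\bT'$ is stable. Hence $g\hat Cg\inv$ has index prime to $\ell$ in
$\GF\rtimes\cA$. Finally $C$ is a permutation group of small degree, whose
generators are found by enumeration if $n\le8$ and from the cycles of $w\phi$ if
$n\ge9$. The preimage in $\hat C$ of a Sylow $\ell$-subgroup of $C$, conjugated by
$g$, gives the required group.
\end{proof}

\subsection*{Recognition}
\begin{proposition}\label{recognition}
Let $H$ be a perfect matrix group with $H/\Rad(H)\simeq S$, and let a list of
elements of $H$ be given. For some epimorphism $\kappa:H\to S$, we can find the
images of the listed elements and preimages of the standard generators.
\end{proposition}
The idea of looking for the Lie algebra inside $\End(V)$ comes from \cite{Ry}, and
that of labelling an eigenbasis to recover the natural module from \cite{MOS}.
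\begin{proof}
If $S$ is not large, we use \ref{known}(6) or enumerate $H/\Rad(H)$. So we assume
$S$ large and put $L=\bar H$.

\begin{lemma}\label{quasisimple}
The characteristic of $S$ is $p$, and $L$ is a quotient of $\Gsc^F$.
\end{lemma}
\begin{proof}
By \cite{LS}, a non-trivial projective representation of $S$ in non-defining
characteristic has degree at least $(q-1)/2>m^2$. So $S$ is not a subgroup of
$\Sym(m^2)$, and by \cite{KP} it is not a section of it. Every non-trivial
quotient of $L$ maps onto $S$, thus $L$ acts trivially on any set of at most $m^2$
points.

Let $J$ be the image of $L$ on a simple constituent of $V\otimes\overline\BF_p$. By
the above $J$ is primitive, so its abelian normal subgroups are scalar. Its
Fitting subgroup $I$ is therefore a $p'$-group of class at most $2$ with a faithful
irreducible representation of degree at most $m$, whence $|I/Z(I)|\le m^2$. Thus
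$J$ acts trivially on $I/Z(I)$ and, being perfect, centralizes $I$. It follows that
$\Rad(J)=I$ is scalar. Hence $L$ is quasi-simple, and by the first sentence $S$ has
characteristic $p$. As $q$ is large, $\Gsc^F$ is the universal cover of $S$.
\end{proof}

Fix an epimorphism $\kappa_0:L\to S$, unknown to the algorithm. Let $\fg$ be the
Lie algebra of $\Gsc$. It is the Weyl module attached to the highest root. Its head
$M_0$ is absolutely simple for $S$. We write $\fg^{(i)}$ for the Frobenius twists,
$0\le i<[K:\BF_p]$. By Lemma \ref{words} we can compute the action of any element
of $S$ on them.

\begin{lemma}\label{adjoint}
For each simple constituent $V_0$ of the $L$-module $V\otimes K$, the images of the
$L$-homomorphisms $\fg^{(i)}\to\End_K(V_0)$ generate the unital algebra
$\End_K(V_0)$. The module $M_0$ is a composition factor of $\End(V)\otimes K$.
\end{lemma}
\begin{proof}
By the theorems of Steinberg and Curtis \cite[Chapters 2 and 20]{Hu}, $V_0$ is a
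tensor product of Frobenius twists of $\Gsc$-modules $V_i$ which are absolutely
simple for $\fg$. The image of the equivariant map $\fg\to\End(V_i)$ thus generates
$\End(V_i)$, whence the first assertion. So some twist of $M_0$ occurs in
$\End(V)\otimes K$. All of them do, since $V$ is defined over $\BF_p$.
\end{proof}

We first prove the proposition for $L$. Let $x_1,\ldots,x_k$ generate $L$ and include
the listed elements. The next two lemmas give a procedure which takes a
composition factor $M$ of $\End(V)\otimes K$ and proposes images $s_j$ for the $x_j$.
If $M\simeq M_0$ then, with probability at least the inverse of a small number,
$s_j=\kappa(x_j)$ for an epimorphism $\kappa$. We will see afterwards how to check a
proposal. So we may try every $M$, with a time limit, and may assume in the two
proofs that $M\simeq M_0$ and that our guesses are right.

\begin{lemma}\label{bounded rank}
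There is such a procedure when $n\le8$.
\end{lemma}
\begin{proof}
Let $\rho$ be the representation of $\bG$ on $M_0$; it is injective on points. Both
$\rho$ and its image are given by equations of bounded degree, since $\rho$ is the
adjoint representation for $p>7$ and only finitely many cases remain. Write $x_M$ for
the matrix of $x\in L$ on $M$. We solve the bounded system
$c\inv(x_j)_Mc\in\rho(\bG)$, $1\le j\le k$. This defines a homomorphism
$\psi:L\to\bG(K)$ by $\rho\psi(x)=c\inv x_Mc$, which we evaluate by solving a bounded
system.

There is a matrix $b$ with $\rho\psi(x)=b\,\rho\kappa_0(x)\,b\inv$. By Lemma
\ref{dense} the group $\{g\in\bG\mid b\rho(g)b\inv\in\rho(\bG)\}$ is all of $\bG$. So
$b$ induces an automorphism of the algebraic group $\rho(\bG)$. It is inner up to a
graph automorphism, which can be non-trivial only in simply laced type, where $\rho$
is an isomorphism onto its image. We guess this graph automorphism and compose $\psi$
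with its inverse. Then $\psi(x)=h\kappa_0(x)h\inv$ for some $h\in\bG$.

For a random $x$, by Lemma \ref{generic}, with probability bounded below $\kappa_0(x)$
is $\GF$-conjugate to a regular element of $\bT$. Changing $\kappa_0$, we may assume
it lies in $\bT$. Conjugating $\psi$ by a solution of a bounded system we get
$\psi(x)\in\bT$ too, so $h$ normalizes $\bT$. Guessing its image in $W$ and conjugating
again, we get $h\in\bT$.

We have $C_\bG(S)=1$, since $M_0$ is absolutely simple for $S$. Therefore $h\in\bT(K)$
once $\psi(L)\le\bG(K)$, and $z=F(h)h\inv$ is the only solution of the bounded system
$F(\psi(x_j))=z\psi(x_j)z\inv$. Lemma \ref{torus} gives $h'\in\bT(K)$ with
$F(h')h'^{-1}=z$. Then $h'^{-1}h\in\GF$, and $\kappa(x)=h'^{-1}\psi(x)h'$ defines an
epimorphism onto $S$.
\end{proof}

\begin{lemma}\label{large rank}
There is such a procedure when $n\ge9$.
\end{lemma}
\begin{proof}
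We first recover the projective action of $L$ on $E$, in an unknown basis and up to
an automorphism of $S$. In type $C_n$ with $p=2$ there is nothing to do, as $M$ is a
Frobenius twist of $E$. Otherwise $M_0$ is the non-trivial composition factor of
$E\otimes E^*$ in type $A$, of $S^2E$ in type $C$, and of $\Lambda^2E$ in types $B$ and
$D$. Its non-zero weights are the roots, each with multiplicity one.

A Coxeter element of $W\phi$, twisted if $\phi\ne1$, has order $O(n)$ and a centralizer
of order $O(n)$. By Lemma \ref{generic}, a random element of $L$ maps with probability
at least $1/O(n)$ to a generic element $t$ of a torus of that type. Its eigenvalues on
$M$ other than $1$ are the $\alpha(t)$ for the roots $\alpha$. They are distinct and lie
in a field $K$ of small degree. Multiplying them in pairs tells us when
$\alpha+\beta=0$ and when $\alpha+\beta=\gamma$. This gives the root strings, hence the
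Cartan integers, hence a labelling of the eigenvalues by the standard root system.

The labelling is correct up to an automorphism of the root system. So, replacing $E$
by $E^*$ in type $A$ if necessary, it is correct for some basis $(e_i)$ of $E$ formed
of weight vectors for the torus of $t$, with weights $\varepsilon_i$; we number them so
that $\varepsilon_1\ne0$. For each root $\alpha$ we thus know the eigenline in $M$ and,
up to a constant, the coordinate $\xi_\alpha$ on it.

For $u$ in the $\bG$-orbit of the line of $e_1$, let $M(u)\subset M$ be the image of
$u\otimes u^\perp$ in type $A$, of $u\cdot u$ in type $C$, and of $u\wedge u^\perp$ in
types $B$ and $D$. The space $M(e_1)$ is a sum of known eigenlines, and
$yM(e_1)=M(\kappa_0(y)e_1)$ for $y\in L$. Assume that all coordinates $u_i$ of $u$ are
non-zero. We claim that from $M(u)$ we can compute each $u_a/u_b$, up to a non-zero
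factor independent of $u$.
\begin{itemize}
\item In type $A$ fix $c\ne a,b$. On $M(u)$ the forms $\xi_{\varepsilon_a-\varepsilon_c}$
and $\xi_{\varepsilon_b-\varepsilon_c}$ are non-zero, and their ratio is a constant times
$u_a/u_b$.
\item In type $C$ the same holds for $\xi_{\varepsilon_a+\varepsilon_c}$ and
$\xi_{\varepsilon_b+\varepsilon_c}$, where $\varepsilon_c\ne\pm\varepsilon_a,\pm\varepsilon_b$.
\item In types $B$ and $D$ fix distinct $a,b,c$, no two of opposite weights. The space
$u^\perp$ projects onto the coordinates $a,b,c$. So the coordinates
$\xi_{bc},\xi_{ca},\xi_{ab}$ of $\Lambda^2E$ satisfy on $M(u)$ just one linear relation,
namely $u_a\xi_{bc}+u_b\xi_{ca}+u_c\xi_{ab}=0$, and its coefficients give the ratio. For
opposite weights we pass through a third index.
\end{itemize}
Taking $b=1$, we compute from $M(u)$ the projective point $\Delta u$, for a fixed
invertible diagonal matrix $\Delta$.

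Choose $\dim E+1$ random elements $y_i\in L$. By Lemma \ref{hyperplane}, with high
probability the points $\kappa_0(y_i)e_1$ form a projective frame, and neither they nor
the $\kappa_0(x_jy_i)e_1$ have a zero coordinate. Their images under $\Delta$ determine
the projective matrix $\Delta\kappa_0(x_j)\Delta\inv$. We do this for each $j$.

Lift these projective matrices to matrices. The derived group of the group they generate
is the quasi-simple classical group, in some basis of its natural module over $K$. View
this module over $\BF_q$, or over $\BF_{q^2}$ in the unitary case. Any simple submodule is
then a copy of the natural module over that field. On it we find the invariant form, if
any, by linear equations, and then a standard basis. In that basis our projective matrices
are the required $s_j$.
\end{proof}

To check a proposal we verify that $s_j\in S$. For each $V_0$ we then compute the linear
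maps $f:\fg^{(i)}\to\End_K(V_0)$ such that $f(s_jv)=x_jf(v)x_j\inv$ for all $j$ and $v$, and
verify that their images generate $\End_K(V_0)$. A correct proposal passes, by Lemma
\ref{adjoint}. If a proposal passes, a word which is trivial on the $s_j$ takes on the $x_j$
a value which is scalar on each $V_0$, thus central in $L$. So $s_j\mapsto x_jZ(L)$ extends
to an epimorphism from a subgroup of $S$ to $L/Z(L)$. By orders it is an isomorphism from $S$,
and the proposal is correct.

Let $s$ be a standard generator. As $Z(L)$ is a $p'$-group, there is a unique $p$-element
$y\in L$ with $\kappa(y)=s$. On each $V_0$ the linear equations $cf(v)=f(sv)c$, for all $f$ and
$v$, determine $y$ up to a scalar, and $y$ is the $p$-part of any non-zero solution. This gives
preimages $\cY$ of the standard generators, and proves the proposition for $L$. Note that
$\cY$ generates $L$, since $L$ is perfect.

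To pass to $H$ it is enough, by Proposition \ref{lift}, to write any $x\in L$ as a word in
$\cY$. Apply what we have just proved to the list $\cY\cup\{x\}$. The resulting epimorphism is
$\alpha\kappa$ for some $\alpha\in\Aut(S)$. The images of $\cY$ give $\alpha$ by Lemma
\ref{automorphisms}, so we obtain $\kappa(x)$. Lemma \ref{words} now gives a word for $x$ modulo
$Z(L)$, which depends only on $\kappa(x)$. If $x$ is a random element, given by a word in $\cY$,
the quotient of its two words is a random element of $Z(L)$. As $|Z(L)|\le n+1$, we find in this
way words for all central elements.
\end{proof}

\section{The construction of the Sylow $\ell$-subgroups}
\begin{theorem}\label{main}
Let $G$ be any matrix group and $\ell$ any prime. In the sense of Definition \ref{setting}, we
can find:
\begin{enumerate}
\item a Sylow $\ell$-subgroup of $G$, and thus an element of order $\ell$ if there is one;
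\item the subgroups $\Rad(G)$ and $O_p(G)$;
\item the $\ell$-part of $|G|$, if $\ell=p$ or $\ell$ is small;
\item the order of $G$, if each abelian composition factor has order $p$ or small order.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $R=\Rad(G)$. Let $H_1,\ldots,H_k$ be the last terms of the derived series of the subgroups
given by \ref{known}(5), and let $S_i$ be the standard copy of $H_iR/R$. Proposition
\ref{recognition} gives preimages $\cY_i\subset H_i$ of the standard generators of $S_i$. They
identify the socle of $G/R$ with $\Pi=S_1\times\cdots\times S_k$, and so define a homomorphism
$\iota:G\to\Aut(\Pi)$ with kernel $R$, whose image contains $\Pi$. If $S$ occurs $k_S$ times
among the $S_i$, we have
$$\Aut(\Pi)=\prod_S\Aut(S)\wr\Sym(k_S),\qquad\Out(\Pi)=\prod_S\Out(S)\wr\Sym(k_S).$$
By Lemma \ref{automorphisms} we can compute in the first group and evaluate its map to the
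second, which is a permutation group of small degree.

\begin{lemma}\label{section}
We can evaluate $\iota$, and find a preimage in $G$ of any element of $\iota(G)$.
\end{lemma}
\begin{proof}
Let $g\in G$. For each $i$ there is a unique $j$ such that $gH_ig\inv$ and $H_j$ do not commute
modulo $R$. These two groups generate a perfect group whose quotient by its radical is $S_j$. We
apply Proposition \ref{recognition} to it, with the list $\cY_j\cup g\cY_ig\inv$. The images of
$\cY_j$ and of $g\cY_ig\inv$ are the images of the standard generators under two automorphisms
$\alpha$ and $\beta$. The isomorphism $S_i\to S_j$ induced by $g$ is $\alpha\inv\beta$.

Given $a\in\iota(G)$, by \ref{known}(4) we find $g\in G$ with the same image as $a$ in
$\Out(\Pi)$. We write the components of $\iota(g)\inv a\in\Pi$ as words by Lemma \ref{words}, and
evaluate them on the $\cY_i$.
\end{proof}

Take a random $g\in G$ and let $g'$ be the preimage of $\iota(g)$ given by Lemma \ref{section}. It
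is computed from the normal form of $\iota(g)$ alone, so $g'^{-1}g$ is a nearly uniform element of
$R$. A small number of such elements generate $R$.

For each $S$, form the wreath product of the group given by Proposition \ref{overgroup} with a
Sylow $\ell$-subgroup of $\Sym(k_S)$. The product $D$ of these groups is solvable, of index prime
to $\ell$ in $\Aut(\Pi)$. Thus $D\cap\Pi$ has index prime to $\ell$ in $\Pi$, and the image of $D$
contains a Sylow $\ell$-subgroup of $\Out(\Pi)$.

By \ref{known}(4) we find a Sylow $\ell$-subgroup $P_0$ of the image of $G$ in $\Out(\Pi)$, and
replace $D$ by a conjugate whose image contains $P_0$. Using a presentation of that image and a
normal closure, we find the preimage $D_0$ of $P_0$ in $D$. Since $\Pi\le\iota(G)$ we have
$D_0\le\iota(G)$, and since $D_0\cap\Pi=D\cap\Pi$ the index is prime to $\ell$.

The group generated by $R$ and by preimages of the generators of $D_0$ is therefore a solvable
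subgroup of $G$ of index prime to $\ell$. Proposition \ref{solvable} applied to it gives (1).

We have already found $R$. If $P$ is a Sylow $p$-subgroup of $G$, then $O_p(G)$ is the kernel of
$P\to\bar G$, which we find by \ref{known}(3); this proves (2). Applying \ref{known}(3) to the Sylow
$\ell$-subgroup gives (3). Applying it to $R$ gives (4), since $|G/R|$ is $|\Pi|$ times the order of
the image of $G$ in $\Out(\Pi)$.

All told we call a polynomial number of randomized subroutines, and the error probability of each
can be made exponentially small. This gives the bound required in Definition \ref{setting}.
\end{proof}

\begin{remark}
One should not expect (3) for all $\ell$. If $a\in\BF_p^\times$ has order $\ell$, the group
generated by $\mathrm{diag}(a,a^x)$ and $\mathrm{diag}(a^y,a^z)$ has order $\ell$ or $\ell^2$
according as $z\equiv xy\pmod\ell$ or not. Deciding which is the decisional Diffie--Hellman problem.
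\end{remark}

\begin{remark}
The algorithm does not certify its output, and we have not tried to keep the degree of the
polynomial bound low. We do not treat the problem of conjugating one given Sylow subgroup to
another, which \cite{K} also solves for permutation groups.
\end{remark}

\section{Appendix}
This appendix proves four facts about tori and random elements, with the notation of Section 3. An
element of a maximal torus is {\em generic} if it lies in the kernel of no non-zero sum of at most
three roots; it is then regular. Short roots have length $1$.

\begin{lemma}\label{generic}
Let $\bT'$ be an $F$-stable maximal torus of type $w$. A character $\chi\ne0$ of $\bT'$ has order at
least $(q-1)/((n+1)\|\chi\|)$ on $\bT'\cap S$. If $S$ is large, the generic elements of tori of type
$w$ form a proportion at least $1/(2|C_W(w\phi)|)$ of $S$.
\end{lemma}
\begin{proof}
If $\chi$ has order $e$ on $\bT'^F$, then $e\chi=(F-1)\lambda$ for a non-zero element $\lambda$ of the
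root lattice. As $F$ is $q$ times an isometry, $e\|\chi\|\ge(q-1)\|\lambda\|\ge q-1$. The first
assertion follows, since $|\GF:S|\le n+1$.

There are $O(n^6)$ sums of at most three roots, so the proportion of non-generic elements in
$\bT'\cap S$ is $O(n^7/q)$. This is less than $1/2$, as $n\le N$. There are
$|\GF:\bT'^F|/|C_W(w\phi)|$ tori of type $w$, a regular element lies in only one maximal torus, and
$|\GF:\bT'^F|=|S:\bT'\cap S|$.
\end{proof}

\begin{lemma}\label{dense}
Let $S$ be large and $n\le8$. A closed subgroup $\bJ$ of $\bG$ which contains $S$ and is defined by
equations of bounded degree is equal to $\bG$.
\end{lemma}
\begin{proof}
On $\bT$ each equation is a linear combination of characters of bounded length. By Lemma
\ref{generic} these characters remain distinct on $\bT\cap S$, thus linearly independent. So the
equations vanish on $\bT$, that is $\bT\le\bJ$. Then $\bJ\cap\bU^\pm$ is stable under $\bT$, hence a
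product of root subgroups. It contains $(\bU^\pm)^F$, which has a non-trivial component at each
simple root or its negative. So $\bJ$ contains the corresponding root subgroups, and these generate
$\bG$.
\end{proof}

\begin{lemma}\label{torus}
Let $\theta$ be an automorphism of $(K^\times)^n$ of small order $r$, given by an integer matrix. We
can find its group of fixed points. Given $z$ of the form $t\inv\theta(t)$, we can find such a $t$.
\end{lemma}
\begin{proof}
The fixed points are generated by the $(\lambda^{a_1},\ldots,\lambda^{a_n})$, where $a$ runs over
generators of the kernel of $\theta-1$ modulo $|K^\times|$ and $\lambda$ over generators of $K^\times$.
The former come from a Smith normal form, and for the latter we take a small number of random
elements.

For the equation, split $K^\times$ into its part for the primes dividing $r$ and its part prime to
$r$. The order of the first has only small prime factors, so discrete logarithms in it are computed
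digit by digit, and the equation becomes a system of linear congruences. In the second, put
$z_i=z\,\theta(z)\cdots\theta^{i-1}(z)=t\inv\theta^i(t)$. Then $\prod_{0\le i<r}z_i$ is $t^{-r}$ times a
fixed point, so its $(-r)$-th root is a solution.
\end{proof}

\begin{lemma}\label{hyperplane}
Let $n\ge9$. Given a point and a hyperplane of the projective space of $E$ over $\overline\BF_p$, the
proportion of elements of $S$ which send the point into the hyperplane is $O(n^2/q)$.
\end{lemma}
\begin{proof}
Let $\Omega\le\GL(E)$ be the quasi-simple group above $S$. Let $e$ span the point and $\lambda$ be an
equation of the hyperplane. The proof of Lemma \ref{words} writes every element of $\Omega$ as a
product of elements taken from a fixed sequence of $O(n^2)$ root groups, twisted or not. Thus $\Omega$
is the image of some $\BF_q^k$ under a polynomial map $P$ of degree $O(n^2)$. For $y\in\Omega$ the
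polynomial $\lambda(yP(a)e)$ is non-zero, since $\Omega$ is absolutely irreducible. By the
Schwartz--Zippel lemma it vanishes for a proportion $O(n^2/q)$ of the $a\in\BF_q^k$. For $y$ and $a$
uniform, $yP(a)$ is uniform in $\Omega$.
\end{proof}

\end{document}
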